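\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts,bm}

\def\re{{\rm Re}}
\def\im{{\rm Im}}
\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathfrak{F}}
\def\LL{\mathcal{L}}
\def\CC{\mathcal{C}}
\def\DD{\mathcal{D}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}

\begin{document}
\centerline{\Large\bf The Number of Automorphic $L$-functions}
\centerline{\Large\bf of Bounded Conductor}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract} \,{Let $\F_n(Q)$ be the set of cuspidal automorphic representations of $GL_n$ over $\Q$ with analytic conductor at most $Q$. Using the functional equation of Rankin-Selberg $L$-functions and a Kuznetsov formula without off-diagonal terms, we prove that $|\F_n(Q)|=Q^{n+1}(2+n^{-1}\log Q)^{O(n^2)}$ for $Q\geq A^n$, where $A$ and the implied constant are absolute. Consequently the number of cuspidal $L$-functions of all degrees with conductor at most $Q$ lies between two fixed positive powers of $Q^{\log Q}$, and almost all of them have degree $\asymp\log Q$.}

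\medskip

\section{Introduction}
The analytic conductor of Iwaniec and Sarnak \cite{IS2000} serves as a height function on the set of automorphic $L$-functions, and one would like to know how many $L$-functions have conductor at most $Q$. In 2006, Brumley \cite{Br2006} proved that there are finitely many in each degree $n$. Brumley, Thorner and Zaman \cite{BTZ2022} bounded their number by $O_{n,\epsilon}(Q^{2n+\epsilon})$. Brumley and Mili\'cevi\'c \cite{BM2024} conjectured an asymptotic formula $c_nQ^{n+1}$. They proved it for $n\leq 2$, and obtained its analogue for forms spherical at infinity when $n\geq 3$. A weighted count in level one is due to Jana \cite{Ja2021}.

In these works the degree is fixed. However, an $L$-function of conductor $Q$ can have degree as large as a constant times $\log Q$, so the size of the whole family depends on how the count varies with $n$. To our knowledge, the order of magnitude of the logarithm of this size has not been determined. In this paper we determine it, by proving upper and lower bounds which have the conjectured exponent $n+1$ and are uniform in the degree.
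\medskip

We use the following notation.
\begin{itemize}
\item $\F_n$ is the set of cuspidal automorphic representations $\pi$ of $GL_n(\A_\Q)$ whose central character is trivial on $\R_{>0}$. This normalization picks one representation from each family of twists $\pi\otimes|\det|^{s}$.
\item For $\pi\in\F_n$, let $N_\pi$ be the arithmetic conductor, and write $L(s,\pi_\infty)=\prod_{j=1}^n\Gamma_\R(s+\mu_j)$ with $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$. As in \cite{IK2004}, the analytic conductor is
\[
C(\pi)=N_\pi\prod_{j=1}^n(3+|\mu_j|).
\]
\item For $Q\geq 1$ we put
\[
\F_n(Q)=\{\pi\in\F_n:\ C(\pi)\leq Q\},\qquad \F(Q)=\bigcup_{n\geq 1}\F_n(Q),\qquad \LL=2+\frac{\log Q}{n}.
\]
\end{itemize}
\medskip

\begin{thm}\label{thm-main}
There is an absolute constant $A$ such that, for all $n\geq 2$ and $Q\geq A^n$,
\begin{equation}\label{main-formula}
\LL^{-An^2}Q^{n+1}\leq|\F_n(Q)|\leq \LL^{An^2}Q^{n+1}.
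\end{equation}
The upper bound holds for all $Q\geq 1$.
\end{thm}

A condition of the shape $Q\geq A^n$ is needed for the lower bound, since $\F_n(Q)$ is empty for $Q<3^n$. The theorem gives
\[
\log|\F_n(Q)|\sim(n+1)\log Q\qquad\text{as } Q^{1/n}\rightarrow\infty,
\]
uniformly in $n$. For fixed $n$ it gives $|\F_n(Q)|\ll_n Q^{n+1}(\log Q)^{An^2}$ with no restriction at infinity, which reduces the exponent $2n$ of \cite{BTZ2022} to the optimal one. We do not obtain the asymptotic formula conjectured in \cite{BM2024}. Summing over $n$, we get the size of the whole family.

\begin{cor}\label{cor-main}
There are absolute constants $c_1,c_2,c_3>0$ such that, for all large $Q$,
\[
\exp\left(c_1(\log Q)^2\right)\leq|\F(Q)|\leq\exp\left(c_2(\log Q)^2\right).
\]
The proportion of $\pi\in\F(Q)$ of degree less than $c_3\log Q$ is at most $\exp(-c_3(\log Q)^2)$.
\end{cor}

The upper bound comes from a local statement, Proposition \ref{prop-cell}. Up to a factor $\LL^{O(n^2)}$, the number of $\pi$ with given inertial types and with archimedean parameters in a unit box is at most the square root of the conductor of $\pi\times\tilde\pi$. Rankin-Selberg $L$-functions are used to separate cusp forms in \cite{DK2000}, \cite{Br2006} and \cite{BTZ2022}, through the near orthogonality of their coefficients. We work instead with sums of square-root length and keep the dual sum. On such a set of $\pi$ the root number of $\pi\times\tilde\pi'$ is a function of $\pi$ times a function of $\pi'$, so both sums are close to kernels of small rank.
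\medskip

Section 2 collects the local theory, a summation formula for Rankin-Selberg coefficients, and the Kuznetsov formula for our test function. Section 3 contains the proofs of Theorem \ref{thm-main} and Corollary \ref{cor-main}. The lower bound in (\ref{main-formula}) comes from the diagonal term of the Kuznetsov formula, after the harmonic weights have been removed with the help of a moment twisted by Hecke eigenvalues.

\section{Preliminaries}
Throughout, $n\geq 2$, all implied constants are absolute, and $K$ denotes a large absolute constant which may change from one occurrence to the next. The constants $K_0,K_1,\dots$ are absolute and fixed. We often use
\[
K^{n^2}(n\log Q)^{Kn}\leq\LL^{O(n^2)},\qquad Q^n\leq e^{n^2\LL}.
\]

\subsection{Local components}
For the facts in this subsection see \cite{JPSS1983} and the appendix of \cite{RS1996}.

For each place $v$, fix an ordered set $\DD_v$ of representatives for the unitary discrete series representations of the groups $GL_m(\Q_v)$, $m\geq 1$, modulo twists by $|\det|^{it}$. We take it to contain the trivial character. For $\sigma\in\DD_v$ let $m(\sigma)$ be its degree. For $v=p$ let $a(\sigma)$ be its conductor exponent. One has $a(\sigma)\geq\max(1,m(\sigma)-1)$ unless $\sigma$ is the trivial character. For $v=\infty$ we choose the representatives so that $L(s,\sigma)$ is
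\[
\Gamma_\R(s+k)\ \text{ with } k\in\{0,1\},\qquad\text{or}\qquad \Gamma_\R(s+k)\Gamma_\R(s+k+1)\ \text{ with } k\in\tfrac12\Z_{>0},
\]
and we write $k=k(\sigma)$.

Let $\pi\in\F_n$. Since $\pi_v$ is generic and unitary, it is induced from
\begin{equation}\label{induced}
\sigma_1|\det|^{s_1}\otimes\cdots\otimes\sigma_r|\det|^{s_r},\qquad \sigma_i\in\DD_v,\quad |\re(s_i)|<\tfrac12 .
\end{equation}
We list the $\sigma_i$ in order and call $(\sigma_1,\dots,\sigma_r)$ the \emph{type} of $\pi_v$. For every $\pi$ and $v$ we fix one choice of the $s_i$. At $v=p$ we write $z_{i,p}(\pi)=p^{-s_i}$, and at $v=\infty$ we write $\bm s(\pi)=(s_1,\dots,s_r)$.

We say that two elements of $\F_n$ lie in the same \emph{cell} if they have the same type at every place and the same integers $t_i=\lfloor\im(s_i)\rfloor$ at infinity. The centre of the cell is the point $\bm s^0$ with coordinates $s_i^0=\sqrt{-1}\,(t_i+\frac12)$. For $\pi$ in the cell one has $|s_i(\pi)-s_i^0|<1$.

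If $\pi_v$ and $\pi'_v$ have the same type, then
\begin{equation}\label{multiplicative}
L(s,\pi_v\times\tilde\pi'_v)=\prod_{i,j}L(s+s_i-s_j',\sigma_i\times\tilde\sigma_j),
\end{equation}
and similarly for the $\varepsilon$-factors, which we take with respect to the standard additive character.

\subsubsection{Finite places}
Let $\sigma,\sigma'\in\DD_p$ have degrees $m,m'$. Then $L(s,\sigma\times\tilde\sigma')^{-1}$ is a product of at most $mm'$ factors $1-\alpha p^{-s}$ with $|\alpha|\leq1$. The $\varepsilon$-factor is a constant times $p^{a(\sigma\times\tilde\sigma')(1/2-s)}$, and by \cite{BH1997},
\begin{equation}\label{BH}
a(\sigma\times\tilde\sigma')\leq m'a(\sigma)+m\,a(\sigma').
\end{equation}

\subsubsection{The infinite place}
For $\sigma,\sigma'\in\DD_\infty$, the function $L(s,\sigma\times\tilde\sigma')=L(s,\tilde\sigma\times\sigma')$ is a product of $m(\sigma)m(\sigma')$ factors $\Gamma_\R(s+b)$ with $0\leq b\leq k(\sigma)+k(\sigma')+1$. The $\varepsilon$-factor does not depend on $s$. Hence, for $\pi,\pi'$ in one cell,
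\begin{equation}\label{arch-factor}
L(s,\pi_\infty\times\tilde\pi'_\infty)=\prod_{\nu=1}^{n^2}\Gamma_\R(s+b_\nu+w_\nu),\qquad w_\nu=s_{i(\nu)}-s'_{j(\nu)},
\end{equation}
where $b_\nu$, $i(\nu)$ and $j(\nu)$ depend only on the cell. For $\tilde\pi_\infty\times\pi'_\infty$ one replaces $w_\nu$ by $-w_\nu$.

Let $N_{\pi\times\tilde\pi}$ be the arithmetic conductor of $\pi\times\tilde\pi$. Taking $\pi'=\pi$ in (\ref{arch-factor}), we define
\[
\CC(\pi)=N_{\pi\times\tilde\pi}\prod_{\nu=1}^{n^2}(1+b_\nu+|w_\nu|).
\]
Put $H_i=1+k(\sigma_i)+|\im(s_i)|$ and $H(\pi)=\prod_iH_i^{m(\sigma_i)}$. Then $1+b_\nu+|w_\nu|\leq 3H_{i(\nu)}H_{j(\nu)}$, and $3+|\mu|\geq H_i/2$ for each parameter $\mu$ of the $i$-th block. Together with (\ref{BH}), this gives
\begin{equation}\label{conductor-bounds}
N_\pi H(\pi)\leq 2^nC(\pi),\qquad \CC(\pi)\leq 3^{n^2}N_{\pi\times\tilde\pi}H(\pi)^{2n}\leq 12^{n^2}C(\pi)^{2n}.
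\end{equation}

\subsection{Formal degrees}
Let $\mathbf K_1(p^a)$ be the group of matrices in $GL_m(\Z_p)$ whose last row is congruent to $(0,\dots,0,1)$ modulo $p^a$. By \cite{JPSS1981}, a generic irreducible representation has a non-zero $\mathbf K_1(p^a)$-fixed vector if and only if its conductor exponent is at most $a$.

\begin{lemma}\label{lemma-formal}
For every prime $p$ and all $m,a\geq1$,
\[
\sum_{\substack{\sigma\in\DD_p\\ m(\sigma)=m,\ a(\sigma)=a}}p^{a(\sigma\times\tilde\sigma)/2}\leq 4m\,p^{ma}.
\]
\end{lemma}
\begin{proof}
After unitary unramified twists, the $\sigma$ in the sum are inequivalent square integrable representations of $GL_m(\Q_p)/p^\Z$. Give $GL_m(\Z_p)$ volume one, and let $d(\sigma)$ be the formal degree. By Theorem 3.1 in \cite{HII2008}, $d(\sigma)$ is equal to $|\gamma(0,\sigma,\mathrm{Ad})|$ times a constant depending only on $m$ and $p$. The constant is determined by the Steinberg representation, whose formal degree is $m^{-1}\prod_{j=1}^{m-1}(p^j-1)$. We have $L(s,\sigma\times\tilde\sigma)=\prod_{j=0}^{e-1}(1-p^{-t(s+j)})^{-1}$ for some integers $e,t\geq1$, and so
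\[
d(\sigma)=\frac{t}{m}\,\frac{p^{a(\sigma\times\tilde\sigma)/2}}{1-p^{-te}}\prod_{j=1}^m(1-p^{-j})\geq\frac{p^{a(\sigma\times\tilde\sigma)/2}}{4m}.
\]
On the other hand, Schur orthogonality and Bessel's inequality, applied to the characteristic function of $\mathbf K_1(p^a)$, give
\[
\sum_\sigma d(\sigma)\dim\sigma^{\mathbf K_1(p^a)}\leq \mathrm{vol}(\mathbf K_1(p^a))^{-1}\leq p^{ma}.
\]
Each dimension is at least one, and the lemma follows.
\end{proof}

\subsection{Rankin-Selberg $L$-functions}
For $\pi,\pi'\in\F_n$, write the product of the finite local factors as
\[
L(s,\pi\times\tilde\pi')=\sum_{m\geq1}\frac{\lambda_{\pi\times\tilde\pi'}(m)}{m^s}.
\]
We only need the case where $\pi$ and $\pi'$ lie in one cell. By (\ref{induced}) and (\ref{multiplicative}), the Euler factor at $p$ has at most $n^2$ reciprocal roots, each of modulus less than $p$. Therefore
\begin{equation}\label{abs-conv}
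\sum_{m\geq1}\frac{|\lambda_{\pi\times\tilde\pi'}(m)|}{m^3}\leq\zeta(2)^{n^2}\leq2^{n^2},
\end{equation}
and the same holds for $\tilde\pi\times\pi'$.

The function $\Lambda(s,\pi\times\tilde\pi')=L(s,\pi_\infty\times\tilde\pi'_\infty)L(s,\pi\times\tilde\pi')$ is entire if $\pi\neq\pi'$. If $\pi=\pi'$, its only poles are simple ones at $s=0$ and $s=1$. It is bounded in vertical strips away from the poles, and
\[
\Lambda(s,\pi\times\tilde\pi')=\varepsilon(\pi,\pi')N_*^{\frac12-s}\Lambda(1-s,\tilde\pi\times\pi'),\qquad|\varepsilon(\pi,\pi')|=1
\]
(see \cite{JPSS1983}, \cite{MW1989}, \cite{GS2001}). Here $N_*=N_{\pi\times\tilde\pi}$ depends only on the cell. Since $L(s,\pi_\infty\times\tilde\pi_\infty)$ contains the factor $\Gamma_\R(s)$, the only pole of $L(s,\pi\times\tilde\pi)$ is at $s=1$. We denote the residue by $R(\pi)$. By Lemma a in \cite{HR1995}, the Dirichlet series $\log L(s,\pi\times\tilde\pi)$ has non-negative coefficients.

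\subsection{The summation formula}
Let $B\geq4$ and $\kappa=n^2/B$. Given a cell, we set
\[
\gamma(s;\bm s,\bm s')=N_*^{\frac12-s}\prod_{\nu=1}^{n^2}\frac{\Gamma_\R(1-s+b_\nu-w_\nu)}{\Gamma_\R(s+b_\nu+w_\nu)},
\]
with $w_\nu$ as in (\ref{arch-factor}).

\begin{lemma}\label{lemma-summation}
Let $\pi,\pi'$ lie in one cell and let $X>0$. Then
\begin{align*}
\delta_{\pi,\pi'}\,e^\kappa XR(\pi)={}&\sum_{m\geq1}\lambda_{\pi\times\tilde\pi'}(m)V\left(\frac mX\right)\\
&-\varepsilon(\pi,\pi')\sum_{m\geq1}\frac{\lambda_{\tilde\pi\times\pi'}(m)}{m}\tilde V\left(mX;\bm s(\pi),\bm s(\pi')\right),
\end{align*}
where
\[
V(y)=\frac{1}{\sqrt{4\pi\kappa}}\exp\left(-\frac{\log^2y}{4\kappa}\right),\qquad
\tilde V(y;\bm s,\bm s')=\frac1{2\pi i}\int_{(-B)}\gamma(s;\bm s,\bm s')y^se^{\kappa s^2}ds.
\]
\end{lemma}
\begin{proof}
The first sum equals $\frac1{2\pi i}\int_{(3)}L(s,\pi\times\tilde\pi')X^se^{\kappa s^2}ds$. Move the line to $\re(s)=-B$ and apply the functional equation. The shift is justified because $L(s,\pi\times\tilde\pi')$ grows at most exponentially in vertical strips.
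\end{proof}

The two weights satisfy the following bounds, in which the dependence on $n$ is explicit.

\begin{lemma}\label{lemma-weights}
One has $V(y)\leq\sqrt B\,e^{n^2B}y^{-B}$. Moreover, let $\pi_0,\pi'$ lie in a cell with centre $\bm s^0$, and put $\bm s'=\bm s(\pi')$. For $\re(s)=-B$, the function $\gamma(s;\bm s,\bm s')$ is holomorphic in $\bm s$ on the polydisc $\max_i|s_i-s_i^0|\leq2$, and there
\begin{equation}\label{gamma-integral}
\int_{(-B)}\left|\gamma(s;\bm s,\bm s')e^{\kappa s^2}\right||ds|\leq\CC(\pi_0)^{B+3}(KB)^{2n^2B}.
\end{equation}
In particular $\tilde V(y;\bm s,\bm s')$ is holomorphic on this polydisc, and its modulus is at most $y^{-B}$ times the right side of (\ref{gamma-integral}).
\end{lemma}
\begin{proof}
The bound for $V$ follows from $(\log y-2\kappa B)^2\geq0$.

Let $b\geq0$ and $\re(z)=-\beta\leq-1$. We claim that
\begin{equation}\label{gamma-ratio}
\left|\frac{\Gamma_\R(1+b-z)}{\Gamma_\R(b+z)}\right|\leq K(2+b+2|z|)^{\beta+\frac12}.
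\end{equation}
Put $u=(b+z)/2$, and write $\beta+\frac12=j+\theta$ with $j\in\Z$ and $0\leq\theta<1$. The complex conjugate of $(1+b-z)/2$ is $u+j+\theta$, whose real part is at least $1$. So the left side of (\ref{gamma-ratio}) is at most
\[
|u(u+1)\cdots(u+j-1)|\left|\frac{\Gamma(u+j+\theta)}{\Gamma(u+j)}\right|\leq K(1+|u|+j)^{j+\theta}
\]
by Stirling's formula in the right half plane. This proves the claim.

On the polydisc, $|\re(w_\nu)|\leq\frac52$, which gives the holomorphy. Also $w_\nu$ differs by at most $5$ from its value for the pair $(\pi_0,\pi_0)$. We apply (\ref{gamma-ratio}) with $z=s+w_\nu$, so that $1\leq\beta\leq B+\frac52$. For $s=-B+it$ we have $1+|s|\leq2Be^{|t|/2B}$, and hence
\[
|\gamma(s;\bm s,\bm s')|\leq\left(\CC(\pi_0)\big(K(1+|s|)\big)^{n^2}\right)^{B+3}\leq\CC(\pi_0)^{B+3}(KB)^{2n^2B}e^{n^2|t|}.
\]
Since $|e^{\kappa s^2}|=e^{n^2B-n^2t^2/B}$ and $\int_\R e^{n^2|t|-n^2t^2/B}dt\ll\sqrt B\,e^{n^2B/4}$, we obtain (\ref{gamma-integral}).
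\end{proof}

\subsection{Lower bounds for the residue}
For squarefree $q\geq1$, let $R_q(\pi)$ be the residue at $s=1$ of $L(s,\pi\times\tilde\pi)$ with the Euler factors at $p\mid q$ removed.

\begin{lemma}\label{lemma-residue}
There is an absolute constant $K_1$ with the following property. Let $\pi\in\F_n$ and $X\geq(K_1q^2)^{n^2}C(\pi)^{4n}$, and suppose that
\[
\Sigma:=\sum_{(m,q)=1}\lambda_{\pi\times\tilde\pi}(m)\exp\left(-\frac{\log^2(m/X)}{n^2}\right)\geq1 .
\]
Then $R_q(\pi)\geq K^{-n^2}\Sigma/X$. In particular, for $\pi\in\F_n(Q)$,
\begin{equation}\label{residue-crude}
R(\pi)\geq e^{-Kn^2\LL}.
\end{equation}
\end{lemma}
\begin{proof}
Repeat the proof of Lemma \ref{lemma-summation} with $B=4$ and with the Euler factors at $p\mid q$ removed. On $\re(s)=-4$ their reciprocals contribute at most $\prod_{p\mid q}(1+p^5)^{n^2}\leq q^{6n^2}$. By (\ref{abs-conv}), (\ref{gamma-integral}) and (\ref{conductor-bounds}),
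\[
\left|\frac{\Sigma}{\sqrt\pi\,n}-e^{n^2/4}XR_q(\pi)\right|\leq(Kq^6)^{n^2}C(\pi)^{14n}X^{-4}\leq\frac1{4n}
\]
if $K_1$ is large. This gives the first assertion.

For (\ref{residue-crude}) we use an observation of Brumley \cite{Br2006}. Choose a prime $\ell\nmid N_\pi$ with $\ell\ll\log Q$. By Cauchy's identity, $\lambda_{\pi\times\tilde\pi}(\ell^{jn})$ is the sum of the squared moduli of the Schur polynomials of degree $jn$ in the Satake parameters of $\pi_\ell$. One of these is the $j$-th power of the determinant, so $\lambda_{\pi\times\tilde\pi}(\ell^{jn})\geq1$. Take $q=1$, and let $X$ be the least admissible power of $\ell^n$. Then $\Sigma\geq1$ and $X\leq e^{Kn^2\LL}$.
\end{proof}

\subsection{The choice of the test function}\label{subsec-test}
Let $G=GL_n$, let $U$ be the group of upper triangular unipotent matrices, and let $P$ be the stabilizer of the row vector $e_n=(0,\dots,0,1)$. Let $Z_+\simeq\R_{>0}$ be the connected centre of $G(\R)$, and let $\delta$ be the modulus character of the Borel subgroup. The Haar measures give volume one to $U(\Q)\backslash U(\A)$, to each $U(\Z_p)$ and to each $G(\Z_p)$, and $Z_+$ carries the measure $dz/z$.

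Let $\psi(x)=\psi_0(x/3)$, where $\psi_0$ is the standard character of $\Q\backslash\A$. Thus $\psi_p$ is unramified for $p\neq3$, and $\psi_3$ has conductor $3\Z_3$. We put $\psi(u)=\psi(u_{12}+\cdots+u_{n-1,n})$ for $u\in U(\A)$.

Let $I\subset G(\Z_3)$ be the group of matrices which are upper triangular unipotent modulo $3$, and let
\[
\chi(k)=\psi_3\left(k_{12}+\cdots+k_{n-1,n}+k_{n1}/3\right),\qquad k\in I.
\]
This is an affine generic character of $I$. The representation compactly induced from any extension of $\chi$ to $\Q_3^\times I$ is a finite direct sum of irreducible supercuspidal representations of conductor $3^{n+1}$ (see \cite{GR2010}, \cite{KL2015}). Hence a function on $G(\Q)\backslash G(\A)$ which transforms under $I$ by $\chi$ is cuspidal.

Let $N$ be a positive integer prime to $3$. Let $m$ be either $1$ or a prime not dividing $3N$. Fix a non-zero real function $\omega\in C^\infty(\R)$ supported in $[-1,1]$. We define $f_m=\prod_vf_{m,v}$ on $G(\A)$ as follows, where $u\in U(\Q_v)$ and each factor vanishes outside the set indicated.
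\begin{itemize}
\item At infinity, for $a=\mathrm{diag}(e^{x_1},\dots,e^{x_n})$ and $k\in O(n)$,
\[
f_{m,\infty}(uak)=\psi(u)\delta(a)^{1/2}F(x),\qquad F(x)=c\prod_{i=1}^{n-1}\omega(x_i-x_n).
\]
\item At $3$, $f_{m,3}(uk)=\psi(u)\chi(k)$ for $k\in I$.
\item At $p$ with $p^j\,\|\,N$ and $j\geq1$, $f_{m,p}(uk)=\psi(u)$ for $k\in\mathbf K_1(p^j)$.
\item At $p\nmid3N$, $f_{m,p}(ud_pk)=\psi(u)\delta(d_p)^{1/2}$ for $k\in G(\Z_p)$. Here $d_p=\mathrm{diag}(p,1,\dots,1)$ if $p=m$, and $d_p=1$ for every other prime.
\end{itemize}
The norm of $f_m$ in $L^2(Z_+U(\A)\backslash G(\A),\psi)$ does not depend on $m$, and we choose $c>0$ so that it is $1$.

\subsection{The Kuznetsov formula}\label{subsec-kuznetsov}
The Poincar\'e series
\[
\Theta_m(g)=\sum_{\gamma\in U(\Q)\backslash G(\Q)}f_m(\gamma g)
\]
is a smooth, compactly supported, cuspidal function on $Z_+G(\Q)\backslash G(\A)$. Let $\Theta_{m,\pi}$ be its projection to $\pi\in\F_n$, and define the harmonic weight
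\[
w(\pi)=\|\Theta_{1,\pi}\|^2 .
\]
If $w(\pi)\neq0$, then $\pi_\infty$ is spherical and $N_\pi\mid3^{n+1}N$. We write $\lambda_\pi(m)$ for the Dirichlet coefficients of $L(s,\pi)$.

The disappearance of the off-diagonal terms in large level is familiar (compare \cite{Bl2023}). We need it in a range that does not depend on $n$.

\begin{lemma}\label{lemma-kuznetsov}
There is an absolute constant $K_0$ such that, for $m\leq N/25$ as above,
\[
\sum_{\pi\in\F_n}w(\pi)|\lambda_\pi(m)|^2=1,\qquad\sum_{\pi\in\F_n}w(\pi)|\lambda_\pi(m)|^2\sum_{j=1}^n|\mu_j(\pi)|^2\leq K_0n .
\]
\end{lemma}
\begin{proof}
Let $\varphi\in\pi$ be a cusp form fixed by $G(\Z_p)$ for all $p\nmid3N$, and let $W_\varphi$ be its $\psi$-Whittaker function. Unfolding gives
\begin{equation}\label{unfold}
\langle\varphi,\Theta_m\rangle=\int_{Z_+U(\A)\backslash G(\A)}W_\varphi(g)\overline{f_m(g)}\,dg .
\end{equation}
By Shintani's formula \cite{Sh1976}, this equals $\lambda_\pi(m)\langle\varphi,\Theta_1\rangle$. Therefore $\|\Theta_{m,\pi}\|^2=w(\pi)|\lambda_\pi(m)|^2$.

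Next, suppose that $\gamma\in G(\Q)$ and that $g$ and $\gamma g$ both lie in the support of $f_m$. We claim that $\gamma\in P(\Q)$. Write $g=g_\infty g_f$, and scale $g$ by $Z_+$ so that $\|e_ng_\infty\|=1$. The diagonal entries in the Iwasawa decomposition of $g_\infty$ then lie in $[e^{-1},e]$. Those of $\gamma g_\infty$ lie in $[e^{-1}z,ez]$, where $z=\|e_n\gamma g_\infty\|$. The finite parts of $g$ and $\gamma g$ have determinants of the same absolute value, so the product formula gives $z\leq e^2$.

Both $e_ng_f$ and $e_n\gamma g_f$ lie in $e_n+N\hat\Z^n$. Hence $v=(e_n\gamma-e_n)/N\in\Q^n$ satisfies
\[
vg_f\in\hat\Z^n,\qquad\|vg_\infty\|\leq\frac{1+e^2}{N}<\frac9N .
\]
Suppose that $v\neq0$, and let $v_i$ be its first non-zero coordinate. Right multiplication by $U$ does not change this coordinate. So the first condition gives $v_i\in m^{-1}\Z$, and then $\|vg_\infty\|\geq1/(em)>9/N$. This contradiction proves the claim.

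Now let $f'$ be a smooth function with the same left equivariance as $f_m$ and with support contained in that of $f_m$. Let $\Theta'$ be its Poincar\'e series. By the claim,
\begin{equation}\label{diagonal}
\langle\Theta',\Theta_m\rangle=\int_{Z_+U(\Q)\backslash G(\A)}\sum_{\gamma\in U(\Q)\backslash P(\Q)}f'(\gamma g)\overline{f_m(g)}\,dg=\langle f',f_m\rangle .
\end{equation}
The last step uses that the sum over $U(\Q)\backslash P(\Q)$ has $\psi$-Whittaker coefficient $f'$. As usual, this is seen by integrating over the columns of $U$ one at a time, starting with the last. Taking $f'=f_m$ proves the first formula.

For the second, let $\Omega=\sum_{i,j}E_{ij}E_{ji}$ be the Casimir element and put
\[
\mathcal H=\frac n2-\Omega-\frac{n^3-n}{12}.
\]
On a spherical $\pi_\infty$ it acts by the real number $\frac n2-\sum_j\mu_j^2$. This is at least $\sum_j|\mu_j|^2$, because $|\re(\mu_j)|<\frac12$. On $f_m$ it acts by applying to $F$ the Toda operator
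\[
\frac n2-\sum_{i=1}^n\partial_i^2+\frac{8\pi^2}{9}\sum_{i=1}^{n-1}e^{2(x_i-x_{i+1})},\qquad \partial_i=\frac{\partial}{\partial x_i}.
\]
The potential is $O(n)$ on the support of $F$. Since $\int\omega\omega'=0$, the functions $\partial_1F,\dots,\partial_{n-1}F$ are orthogonal, and $\partial_nF$ is minus their sum. Thus
\[
\sum_{i=1}^n\|\partial_iF\|^2=2(n-1)\frac{\|\omega'\|^2}{\|\omega\|^2}\|F\|^2 .
\]
It follows that $\langle\mathcal Hf_m,f_m\rangle\leq K_0n$. We conclude by taking $f'=\mathcal Hf_m$ in (\ref{diagonal}) and expanding the left side spectrally.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}
We may assume that $Q\geq3^n$. Theorem \ref{thm-main} follows from the two estimates
\begin{align}
|\F_n(Q)|&\leq\LL^{Kn^2}Q^{n+1},\label{upper}\\
|\F_n(Q)|&\geq\LL^{-Kn^2}Q^{n+1}\qquad(Q\geq K^n).\label{lower}
\end{align}
We prove (\ref{upper}) in sections \ref{subsec-cell} and \ref{subsec-sum}, and (\ref{lower}) in sections \ref{subsec-harmonic} and \ref{subsec-lower}.

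\subsection{The contribution of one cell}\label{subsec-cell}
\begin{prop}\label{prop-cell}
Let $\pi_0\in\F_n(Q)$. The cell of $\pi_0$ contains at most $\CC(\pi_0)^{1/2}\LL^{Kn^2}$ elements of $\F_n(Q)$.
\end{prop}
\begin{proof}
Let $E$ be a large absolute constant, to be chosen at the end. In this proof $K$ does not depend on $E$. Put
\[
B=5\LL,\quad X=\CC(\pi_0)^{1/2},\quad Y=B^{En^2},\quad M=XY,\quad D=\lceil En^2B^2\rceil .
\]
Then $B\geq10$, and $1\leq X^2\leq e^{n^2B}$ by (\ref{conductor-bounds}).

For $m\geq1$, let $\mathcal Z_m$ be the set of functions on the cell of the form
\[
Z(\pi)=\prod_p\prod_iz_{i,p}(\pi)^{e_{i,p}},\qquad e_{i,p}\in\Z_{\geq0},\quad\sum_ie_{i,p}=\mathrm{ord}_p(m).
\]
There are at most $\tau_n(m)$ of them, where $\tau_n$ is the $n$-fold divisor function. Also put
\[
u(\pi)=\prod_p\prod_{i,j}z_{i,p}(\pi)^{a(\sigma_{i,p}\times\tilde\sigma_{j,p})},
\]
where $(\sigma_{i,p})_i$ is the type of the cell at $p$. For fixed $\pi'$ in the cell, (\ref{multiplicative}) and its analogue for $\varepsilon$-factors show that, as functions of $\pi$,
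\begin{itemize}
\item $\lambda_{\pi\times\tilde\pi'}(m)$ is a linear combination of the $Z(\pi)$ with $Z\in\mathcal Z_m$;
\item $\lambda_{\tilde\pi\times\pi'}(m)$ is a linear combination of the $Z(\pi)^{-1}$ with $Z\in\mathcal Z_m$;
\item $\varepsilon(\pi,\pi')$ is a constant multiple of $u(\pi)$.
\end{itemize}

Consider the linear equations in unknowns $x_\pi$,
\begin{equation}\label{linear}
\sum_\pi x_\pi Z(\pi)=0,\qquad\sum_\pi x_\pi\frac{u(\pi)}{Z(\pi)}\left(\bm s(\pi)-\bm s^0\right)^{\bm\alpha}=0,
\end{equation}
for all $m\leq M$, all $Z\in\mathcal Z_m$ and all multi-indices with $|\bm\alpha|\leq D$. If $J$ is the number of equations, then
\[
J+1\leq3(D+1)^nM(1+\log M)^{n-1}\leq M(4En^2B^2)^{2n}\leq XY^2
\]
for $E$ large. So it is enough to show that the cell contains at most $J$ elements of $\F_n(Q)$.

Suppose that it contains $J+1$ of them. Then (\ref{linear}) has a non-zero solution supported on these elements. We scale it so that $|x_\pi|\leq1$ for all $\pi$ and $x_{\pi'}=1$ for some $\pi'$. Multiply the formula of Lemma \ref{lemma-summation} by $x_\pi$ and sum over $\pi$. By (\ref{residue-crude}), the left side becomes
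\begin{equation}\label{left-side}
e^\kappa XR(\pi')\geq e^{-Kn^2B}.
\end{equation}

On the right side we make two approximations. First we truncate both sums at $m\leq M$. By (\ref{abs-conv}) and Lemma \ref{lemma-weights}, the error for each $\pi$ is at most
\[
2^{n^2}\left(\sqrt B\,e^{n^2B}M^3+X^6(KB)^{2n^2B}M^2\right)Y^{-B}\leq B^{Kn^2B}Y^{3-B}.
\]
Then we replace $\tilde V(mX;\bm s,\bm s(\pi'))$ by its Taylor polynomial of total degree $D$ about $\bm s=\bm s^0$. By Lemma \ref{lemma-weights}, this function is bounded by $e^{Kn^2B^2}$ on the polydisc of radius $2$, while $\bm s(\pi)$ lies in the polydisc of radius $1$. Cauchy's estimate on the complex line through $\bm s^0$ and $\bm s(\pi)$ bounds the remainder by $2^{-D}e^{Kn^2B^2}$. By (\ref{abs-conv}), the resulting error for each $\pi$ is at most $M^22^{-D}e^{Kn^2B^2}$.

After these two steps the sum over $\pi$ vanishes, by (\ref{linear}) and the three properties listed above. There are at most $XY^2$ values of $\pi$. Since $B\geq10$, we obtain
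\[
e^\kappa XR(\pi')\leq B^{Kn^2B}Y^{5-B}+e^{Kn^2B^2}Y^42^{-D}\leq B^{(K-E/2)n^2B}+e^{(K-E/2)n^2B^2}.
\]
For $E$ large this contradicts (\ref{left-side}).
\end{proof}

\subsection{The sum over cells}\label{subsec-sum}
Put $\eta=1/\log Q<1$. Choose one $\pi\in\F_n(Q)$ from each cell that meets $\F_n(Q)$, and let $\sum^*$ denote the sum over these. By Proposition \ref{prop-cell} and (\ref{conductor-bounds}),
\begin{equation}\label{rankin}
|\F_n(Q)|\leq\LL^{Kn^2}Q^{n+1+\eta}\sideset{}{^*}\sum_\pi\frac{N_{\pi\times\tilde\pi}^{1/2}}{N_\pi^{n+1+\eta}}\cdot\frac1{H(\pi)^{1+\eta}}.
\end{equation}
A cell is determined by the pairs $(\sigma_i,t_i)$ at infinity and by the types at the finite places. We sum over these two sets of data separately.

\subsubsection{The infinite place}
One has $H_i\geq\frac12(1+k(\sigma_i)+|t_i|)$ and
\[
\sum_{\sigma\in\DD_\infty}\sum_{t\in\Z}(1+k(\sigma)+|t|)^{-m(\sigma)(1+\eta)}\ll\eta^{-1}.
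\]
There are at most $n$ blocks, so the archimedean data contribute at most $(K\log Q)^n$ to the sum in (\ref{rankin}).

\subsubsection{The finite places}
Let $(\sigma_1,\dots,\sigma_r)$ be the type of $\pi_p$. The exponent of $p$ in $N_\pi$ is $\sum_ia(\sigma_i)$. Applying (\ref{BH}) to the pairs $i\neq j$, we see that its exponent in $N_{\pi\times\tilde\pi}$ is at most
\[
\sum_i\Big(a(\sigma_i\times\tilde\sigma_i)+2\big(n-m(\sigma_i)\big)a(\sigma_i)\Big).
\]
Hence the $p$-part of the first fraction in (\ref{rankin}) is at most $\prod_i\xi(\sigma_i)$, where
\[
\xi(\sigma)=p^{\frac12a(\sigma\times\tilde\sigma)-(m(\sigma)+1+\eta)a(\sigma)}.
\]
This quantity does not involve $n$. It equals $1$ for the trivial character, and by (\ref{BH}) it is at most $\frac12$ for every other $\sigma\in\DD_p$. Lemma \ref{lemma-formal} gives
\[
\sum_{\sigma\in\DD_p,\ \sigma\neq1}\xi(\sigma)\leq\sum_{a\geq1}\sum_{m\leq a+1}4m\,p^{-a(1+\eta)}\ll p^{-1-\eta}.
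\]
A type of degree $n$ is determined by its non-trivial members. So the finite places contribute at most
\[
\prod_p\prod_{\sigma\neq1}(1-\xi(\sigma))^{-1}\leq\exp\Big(K\sum_pp^{-1-\eta}\Big)\leq(K\log Q)^K .
\]
Inserting both contributions in (\ref{rankin}) proves (\ref{upper}).

\subsection{The harmonic weights}\label{subsec-harmonic}
Let $K_2$ be a sufficiently large absolute constant. Let $N\geq K_2^n$ be either a power of $2$ or a prime, and let $q$ be the product of the primes dividing $3N$. Let $w(\pi)$ be the weights of section \ref{subsec-kuznetsov}.

\begin{lemma}\label{lemma-w}
For every $\pi\in\F_n$ one has $w(\pi)\leq K^nN^{-n}R_q(\pi)^{-1}$.
\end{lemma}
\begin{proof}
We may assume that $\varphi=\Theta_{1,\pi}$ is non-zero. Let $S$ consist of $\infty$ and the primes dividing $q$. Let $\Phi$ be the function on $\A^n$ which is the product of $\exp(9-\|v_\infty\|^2)$ and the characteristic function of $e_n+N\hat\Z^n$. Its integral over $\A^n$ is $\hat\Phi(0)\leq K^nN^{-n}$. By \cite[\S\S2, 4]{JS1981}, the Rankin-Selberg integral
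\[
\Psi(s)=\int_{U(\A)\backslash G(\A)}|W_\varphi(g)|^2\Phi(e_ng)|\det g|^s\,dg\qquad(\re(s)>1)
\]
has a simple pole at $s=1$ with residue $\hat\Phi(0)\|\varphi\|^2/n$. It factors as $L^S(s,\pi\times\tilde\pi)\Psi_S(s)$, where $\Psi_S$ is the same integral taken over the places in $S$. The integrand is non-negative for real $s$, so Fatou's lemma gives
\[
\Psi_S(1)\leq K^nN^{-n}w(\pi)R_q(\pi)^{-1}.
\]

Let $g\in G(\Q_S)$ lie in the support of $f_1$, with $\|e_ng_\infty\|=1$. For $z\in Z_+$ with $1\leq z\leq e$ we have $\Phi(e_nzg)\geq1$ and $|\det zg|\geq e^{-n}$. Hence the integral of $|W_\varphi|^2$ over the support of $f_1$ in $Z_+U(\Q_S)\backslash G(\Q_S)$ is at most $e^n\Psi_S(1)$. By (\ref{unfold}) and the Cauchy-Schwarz inequality,
\[
w(\pi)^2=|\langle\varphi,\Theta_1\rangle|^2\leq e^n\Psi_S(1),
\]
and the lemma follows.
\end{proof}

A bound of the quality of (\ref{residue-crude}) is too weak to be used here. Instead we show that the residue is large for a substantial part of the family, by taking a high power of a short sum over primes. This use of multiplicativity is in the spirit of Iwaniec \cite{Iw1990}, who applied it to get upper bounds.

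\begin{prop}\label{prop-level}
There are an absolute constant $K_3$ and a positive integer $h\ll n+n^2\log q/\log N$ with the following property. At least
\[
K^{-n^2}(Kh\log N)^{-h}N^n
\]
representations $\pi\in\F_n$ satisfy $N_\pi\mid3^{n+1}N$ and $3^{n+1}\prod_j(3+|\mu_j|)\leq K_3^n$.
\end{prop}
\begin{proof}
Let $\mathcal P$ be the set of primes in $(N/50,N/25]$. None of them divides $3N$, and $|\mathcal P|\gg N/\log N$. Put
\[
T(\pi)=\frac1{|\mathcal P|}\sum_{p\in\mathcal P}|\lambda_\pi(p)|^2 .
\]
Call $\pi$ \emph{good} if $w(\pi)\neq0$, $T(\pi)\geq\frac14$ and $\sum_j|\mu_j|^2\leq4K_0n$. By Lemma \ref{lemma-kuznetsov},
\[
\sum_\pi w(\pi)=\sum_\pi w(\pi)T(\pi)=1,\qquad\sum_\pi w(\pi)T(\pi)\sum_j|\mu_j|^2\leq K_0n .
\]
The $\pi$ with $T(\pi)<\frac14$ contribute at most $\frac14$ to $\sum w(\pi)T(\pi)$, and so do those with $\sum_j|\mu_j|^2>4K_0n$. Thus
\begin{equation}\label{good-mass}
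\sum_{\pi\text{ good}}w(\pi)T(\pi)\geq\frac12 .
\end{equation}
By the inequality of arithmetic and geometric means, a good $\pi$ satisfies the two conditions of the proposition for a suitable $K_3$. In particular $C(\pi)\leq K_3^nN$.

Let $h$ be the least integer for which
\[
X:=(N/50)^h\geq(K_1q^2)^{n^2}(K_3^nN)^{4n}.
\]
Then $h\ll n+n^2\log q/\log N\ll n^2$. The series $\log L(s,\pi\times\tilde\pi)$ has non-negative coefficients, and its coefficient at $p\in\mathcal P$ is $|\lambda_\pi(p)|^2$. The $h$-th term of the exponential series therefore gives
\[
\sum_{\substack{X\leq m\leq2^hX\\(m,q)=1}}\lambda_{\pi\times\tilde\pi}(m)\geq\frac{(|\mathcal P|\,T(\pi))^h}{h!}.
\]
In this range the Gaussian weight of Lemma \ref{lemma-residue} is at least $e^{-h^2/n^2}\geq K^{-h}$. For good $\pi$ we get
\[
\Sigma\geq\left(\frac{N\,T(\pi)}{Kh\log N}\right)^h\geq1,
\]
where the last inequality holds because $N\geq K_2^n$ and $K_2$ is large. By Lemma \ref{lemma-residue},
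\[
R_q(\pi)\geq K^{-n^2}\left(\frac{T(\pi)}{Kh\log N}\right)^h .
\]
Since $T(\pi)\geq\frac14$, Lemma \ref{lemma-w} now gives $w(\pi)T(\pi)\leq K^{n^2}(Kh\log N)^hN^{-n}$. The proposition follows from (\ref{good-mass}).
\end{proof}

\subsection{The lower bound}\label{subsec-lower}
Let $Q\geq(2K_2K_3)^n$ and put $N_0=QK_3^{-n}$. For $N_0/2<N\leq N_0$, all the representations of Proposition \ref{prop-level} lie in $\F_n(Q)$.

First let $N$ be the power of $2$ in this interval. Then $q=6$ and $\log N\geq n$, so $h\ll n$ and
\begin{equation}\label{lower-weak}
|\F_n(Q)|\geq K^{-n^2}(n\log Q)^{-Kn}Q^n\geq\LL^{-Kn^2}Q^n .
\end{equation}
Let $K_4$ be a large absolute constant. If $Q\leq\LL^{K_4n^2}$, then (\ref{lower-weak}) already implies (\ref{lower}).

Suppose now that $Q>\LL^{K_4n^2}$. Then $n\LL>K_4n^2\log2$, so $\LL>n$. For each prime $N\in(N_0/2,N_0]$ we have $h\ll n^2$ and $h\log N\ll\LL^4$. Proposition \ref{prop-level} therefore supplies at least $\LL^{-Kn^2}Q^n$ representations, with $K$ independent of $K_4$. Those unramified at $N$ lie in $\F_n(K_3^n)$, which has at most $K^{n^2}$ elements by (\ref{upper}). For $K_4$ large, at least half of the representations are thus ramified at $N$. Each of these determines $N$, as the only prime other than $3$ dividing its conductor. Summing over the $\gg N_0/\log Q$ primes $N$ gives (\ref{lower}). This completes the proof of Theorem \ref{thm-main}.

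\subsection{Proof of Corollary \ref{cor-main}}
The set $\F_1(Q)$ consists of primitive Dirichlet characters, so $|\F_1(Q)|\leq Q^2$. The set $\F_n(Q)$ is empty for $n>\log Q$. For $2\leq n\leq\log Q$ we have $n^2\log\LL\ll n\log Q$, and (\ref{upper}) gives
\begin{equation}\label{crude-upper}
|\F_n(Q)|\leq Q^{Kn}.
\end{equation}
Summing over $n$ proves the upper bound for $|\F(Q)|$.

For the lower bound, let $K_5$ be a large absolute constant and take $n=\lfloor(\log Q)/K_5\rfloor$. For large $Q$ we have $K_5n\leq\log Q\leq2K_5n$, and Theorem \ref{thm-main} gives
\[
\log|\F_n(Q)|\geq n^2\big(K_5-A\log(2+2K_5)\big)\geq n^2\geq c_1(\log Q)^2 .
\]
Finally, by (\ref{crude-upper}), at most $\exp(Kc_3(\log Q)^2)$ elements of $\F(Q)$ have degree less than $c_3\log Q$. The last assertion follows on choosing $c_3$ with $(K+1)c_3\leq c_1$.

\begin{thebibliography}{JPSS1983}

\bibitem[Bl2023]{Bl2023}
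V. Blomer, \emph{Density theorems for $GL(n)$}, Invent. Math. 232, 2023.

\bibitem[Br2006]{Br2006}
F. Brumley, \emph{Effective multiplicity one on $GL_N$ and narrow zero-free regions for Rankin-Selberg $L$-functions}, Amer. J. Math. 128, 2006.

\bibitem[BM2024]{BM2024}
F. Brumley and D. Mili\'cevi\'c, \emph{Counting cusp forms by analytic conductor}, Ann. Sci. \'Ec. Norm. Sup\'er. 57, 2024.

\bibitem[BTZ2022]{BTZ2022}
F. Brumley, J. Thorner and A. Zaman, \emph{Zeros of Rankin-Selberg $L$-functions at the edge of the critical strip}, J. Eur. Math. Soc. 24, 2022.

\bibitem[BH1997]{BH1997}
C. J. Bushnell and G. Henniart, \emph{An upper bound on conductors for pairs}, J. Number Theory 65, 1997.

\bibitem[DK2000]{DK2000}
W. Duke and E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139, 2000.

\bibitem[GS2001]{GS2001}
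S. Gelbart and F. Shahidi, \emph{Boundedness of automorphic $L$-functions in vertical strips}, J. Amer. Math. Soc. 14, 2001.

\bibitem[GR2010]{GR2010}
B. H. Gross and M. Reeder, \emph{Arithmetic invariants of discrete Langlands parameters}, Duke Math. J. 154, 2010.

\bibitem[HII2008]{HII2008}
K. Hiraga, A. Ichino and T. Ikeda, \emph{Formal degrees and adjoint $\gamma$-factors}, J. Amer. Math. Soc. 21, 2008.

\bibitem[HR1995]{HR1995}
J. Hoffstein and D. Ramakrishnan, \emph{Siegel zeros and cusp forms}, Int. Math. Res. Notices 1995 (6), 1995.

\bibitem[Iw1990]{Iw1990}
H. Iwaniec, \emph{Small eigenvalues of Laplacian for $\Gamma_0(N)$}, Acta Arith. 56, 1990.

\bibitem[IK2004]{IK2004}
H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem[IS2000]{IS2000}
H. Iwaniec and P. Sarnak, \emph{Perspectives on the analytic theory of $L$-functions}, Geom. Funct. Anal., Special Volume, Part II, 2000.

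\bibitem[JPSS1981]{JPSS1981}
H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256, 1981; correction by H. Jacquet, Pacific J. Math. 260, 2012.

\bibitem[JPSS1983]{JPSS1983}
H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Rankin-Selberg convolutions}, Amer. J. Math. 105, 1983.

\bibitem[JS1981]{JS1981}
H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103, 1981.

\bibitem[Ja2021]{Ja2021}
S. Jana, \emph{Applications of analytic newvectors for $GL(n)$}, Math. Ann. 380, 2021.

\bibitem[KL2015]{KL2015}
A. Knightly and C. Li, \emph{Simple supercuspidal representations of $GL(n)$}, Taiwanese J. Math. 19, 2015.

\bibitem[MW1989]{MW1989}
C. M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 22, 1989.

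\bibitem[RS1996]{RS1996}
Z. Rudnick and P. Sarnak, \emph{Zeros of principal $L$-functions and random matrix theory}, Duke Math. J. 81, 1996.

\bibitem[Sh1976]{Sh1976}
T. Shintani, \emph{On an explicit formula for class-1 ``Whittaker functions'' on $GL_n$ over $\mathfrak P$-adic fields}, Proc. Japan Acad. 52, 1976.

\end{thebibliography}
\end{document}
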